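\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Def}[Thm]{Definition}

\renewcommand{\phi}{\varphi}
\renewcommand{\rho}{\varrho}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Iso}{Isom}

\title{Lyapunov exponents of horofunctions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{multiplicative ergodic theorem, horofunction, injective metric space, tropical rank}
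\subjclass[2020]{Primary 37H15; Secondary 53C23, 60B15 and 37F80}

\begin{document}

\begin{abstract}
Karlsson and Ledrappier proved that along a random product of isometries some horofunction decreases at the rate of the drift, and they asked whether the other horofunctions have growth rates too. We answer this question in the negative, both for a simple random walk on a Cayley graph and for a cocycle on a proper injective metric space of finite dimension. The second example shows that the Karlsson--Margulis theorem does not extend to finite-dimensional spaces with a convex bicombing. We then prove that the answer is positive if the metric has finite coarse tropical rank. In this case all horofunctions have growth rates, only finitely many rates occur, and they determine an Oseledets filtration. As a further application of the method, we obtain a multiplicative ergodic theorem for degrees of dominant rational maps in every dimension.
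\end{abstract}

\maketitle

\section{Introduction}

\subsection{Horofunctions without a Lyapunov exponent}

Let \(X\) be a separable metric space with a basepoint \(o\). A \textit{metric functional} on \(X\) is a pointwise limit of functions of the form \(d(z,\cdot)-d(z,o)\), \(z\in X\). The metric functionals form a compact space \(\overline{X}\). If \(X\) is proper, then the limits along sequences that tend to infinity are called \textit{horofunctions}. In Euclidean space these are the linear functionals of norm one, and in a proper \(\operatorname{CAT}(0)\) space they are the Busemann functions.

Horofunctions make it possible to state a law of large numbers for isometries. Throughout, \(T\) is an ergodic measure-preserving transformation of a complete probability space \((\Omega,\mu)\). Let \(g\colon\Omega\to\Iso(X)\) be such that \(\omega\mapsto g(\omega)x\) is measurable for each \(x\in X\) and \(\omega\mapsto d(o,g(\omega)o)\) is integrable. We call
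\[
Z_n(\omega)\coloneqq g(\omega)g(T\omega)\cdots g(T^{n-1}\omega)
\]
an \textit{integrable ergodic cocycle}. Random walks with finite first moment are the basic examples. By Kingman's theorem, \(d(o,Z_no)/n\) converges almost surely to a constant \(\ell\), the \textit{drift}. If the limit
\begin{equation}\label{eq:exponent}
\lim_{n\to\infty}\frac1n\,h(Z_n(\omega)o)
\end{equation}
exists, then we call it the \textit{Lyapunov exponent} of \(h\in\overline X\) at \(\omega\).

Kaimanovich \cite{Kai89} recast the theorem of Oseledets \cite{Ose} as the statement that in a symmetric space of non-compact type \(Z_no\) stays at sublinear distance from a geodesic ray. Karlsson and Margulis \cite{KM} extended this to complete uniformly convex Busemann spaces. For an arbitrary proper space, Karlsson and Ledrappier \cite{KL} proved that almost surely some \(h\) has exponent \(-\ell\), and Gou\"ezel and Karlsson \cite{GK} did so for semicontractions of any metric space. Directly after the statement of \cite[Theorem 3.1]{KL}, Karlsson and Ledrappier ask:
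\begin{quote}
Do limits along trajectories with respect to other horofunctions also exist?
\end{quote}
In the setting of \cite{KM} they do, because horofunctions are convex along geodesic rays. They also exist in Gromov hyperbolic spaces (see \cite{Kai00}, \cite{Sam}). Karlsson and Ledrappier considered it plausible that there are counterexamples in general. Our first result confirms this in the most classical setting, with a horofunction that does not depend on the trajectory. Let \(F\) denote the free group on two generators \(a\), \(b\).

\begin{Thm}\label{thm:lamp}
Let \(Z_n\) be the simple random walk on the standard Cayley graph of \((\Z/2\Z)\wr F\). This graph has a horofunction \(h\) such that almost surely \(h(Z_n)/n\) does not converge.
\end{Thm}

The proof is short. It transplants to the Cayley graph the familiar reason why the mean ergodic theorem fails for the shift on \(\ell_1\). Thus it relies on an infinite-dimensional phenomenon, and one may still hope for a positive answer in finite-dimensional spaces that are non-positively curved in a weak sense.

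A natural class in which to test this is that of injective metric spaces. Recall that \(X\) is \textit{injective} if \(1\)-Lipschitz maps into \(X\) can always be extended from a subspace to the whole domain as \(1\)-Lipschitz maps. The appropriate notion of dimension is Dress's \textit{combinatorial dimension} \cite{Dre}, which we review in Section~\ref{sec:hulls}. By results of Lang \cite[Proposition 3.8]{Lan} and Descombes and Lang \cite[Theorems 1.1 and 1.2]{DL}, a proper injective space of finite combinatorial dimension carries exactly one \textit{convex bicombing}. This is a choice of a geodesic between any two points such that the distance between any two chosen geodesics, parametrized on \([0,1]\), is convex. Such spaces share many features of \(\operatorname{CAT}(0)\) spaces. Nevertheless, we have the following result.

\begin{Thm}\label{thm:injective}
There are a proper injective metric space \(X\) of finite combinatorial dimension, a proper isometric action of \(F\) on \(X\), and an ergodic cocycle \(Z_n\) with increments in \(\{a,b\}\) such that the following holds. For every \(\omega\) there is a horofunction \(h\) of \(X\) with
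\[
\liminf_{n\to\infty}\frac1n\,h(Z_n(\omega)o)=\frac1{16}
\quad\text{and}\quad
\limsup_{n\to\infty}\frac1n\,h(Z_n(\omega)o)=\frac18 .
\]
\end{Thm}

Suppose that \(\xi\colon[0,\infty)\to X\) is a ray of constant speed whose subsegments belong to the convex bicombing. Then \(h\circ\xi\) is convex and Lipschitz for every horofunction \(h\), and so \(h(\xi(t))/t\) converges. This gives the following corollary.

\begin{Cor}\label{cor:KM}
In the situation of Theorem~\ref{thm:injective}, no trajectory satisfies \(d(Z_n(\omega)o,\xi(n))/n\to0\) for a ray \(\xi\) of the convex bicombing.
\end{Cor}

Hence the Karlsson--Margulis theorem has no analogue for convex bicombings, even for isometries of proper spaces of finite dimension. For semicontractions, a finite-dimensional counterexample to ray approximation goes back to Kohlberg and Neyman \cite{KN}.

\subsection{Recovering the Lyapunov spectrum}

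In view of Theorem~\ref{thm:injective}, a positive answer requires a different finiteness condition. We say that \(X\) has \textit{coarse tropical rank at most \(r\)} if there is \(\delta\geq0\) with the following property. For all \(z_0,\dots,z_r\in X\) and \(c_0,\dots,c_r\in\R\) there is an index \(i\) such that
\begin{equation}\label{eq:rank}
d(z_i,x)+c_i\leq\max_{j\neq i}\bigl(d(z_j,x)+c_j\bigr)+\delta\qquad\text{for all }x\in X.
\end{equation}
For \(\delta=0\) this is a bound on the tropical rank of the distance matrix in the sense of Develin, Santos and Sturmfels \cite{DSS}, in the max-plus convention. The additive error plays the same role as in the coarse version of combinatorial dimension due to J{\o}rgensen and Lang \cite{JL}.

Spaces of finite coarse tropical rank include Gromov hyperbolic spaces, the spaces of norms on \(\R^m\) and \(\mathbb{Q}_p^m\), and Garside groups, such as braid groups, with a natural word metric. The class is stable under taking subsets, finite \(\ell_\infty\)-products and injective hulls; see Proposition~\ref{prop:examples}. For all these spaces there is a full Oseledets filtration.

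\begin{Thm}\label{thm:oseledets}
Let \(X\) be a separable metric space of coarse tropical rank at most \(r\), and let \(Z_n\) be an integrable ergodic cocycle of isometries with drift \(\ell\). Then there are \(k\leq r\) and constants \(\ell=\lambda_1>\dots>\lambda_k=-\ell\) such that the following holds. For almost every \(\omega\) there are closed sets
\[
\overline X=H_1(\omega)\supsetneq\dots\supsetneq H_k(\omega)\supsetneq H_{k+1}(\omega)=\varnothing
\]
such that every \(h\in H_i(\omega)\setminus H_{i+1}(\omega)\) has Lyapunov exponent \(\lambda_i\), and
\[
\lim_{n\to\infty}\frac1n\sup_{h\in H_i(\omega)}h(Z_n(\omega)o)=\lambda_i\qquad(1\leq i\leq k).
\]
\end{Thm}

The bound \(k\leq r\) is attained by a generic translation of \(\ell_\infty^m\), where \(k=r=2m\). The space \(X\) need not be proper or geodesic. As in Walters's proof of the linear theorem \cite{Wal}, and in Horbez's work on independent random automorphisms of free groups \cite{Hor}, we argue by induction on the objects that grow slowly. In our setting these form neither a subspace nor a subgroup. The point is that their tropical rank drops, and we deduce this from a lemma of Karlsson and Margulis on subadditive cocycles.

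The argument applies to any stationary family of real sequences of finite rank; see Theorem~\ref{thm:abstract}. This covers a nonlinear cocycle from algebraic dynamics. The \textit{degree} of a rational function on \(\PP^m=\PP^m_\C\) is the common degree of its numerator and denominator, written as coprime forms.

\begin{Thm}\label{thm:rational}
Let \(f\) be a measurable map from \(\Omega\) to a countable set of dominant rational self-maps of \(\PP^m\), and suppose that \(\log\deg f\) is integrable. Then there is a set \(\Lambda\subset[0,\infty)\) with at most \(m\) elements such that for almost every \(\omega\) and every non-constant \(P\in\C(\PP^m)\) the limit
\[
\lambda(\omega,P)\coloneqq\lim_{n\to\infty}\frac1n\log\deg\bigl(P\circ f(\omega)\circ f(T\omega)\circ\dots\circ f(T^{n-1}\omega)\bigr)
\]
exists and lies in \(\Lambda\). For each \(\lambda\in\Lambda\), the constants together with the functions satisfying \(\lambda(\omega,P)\leq\lambda\) form a subfield of \(\C(\PP^m)\).
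\end{Thm}

The earlier results that we know of concern the degree of the composition itself, which corresponds to the top exponent. Hindes \cite{Hin} proved a law of large numbers for it, and Dang and Tiozzo \cite{DT} proved a central limit theorem for plane Cremona transformations.

\section{Tropical rank and injective hulls}

\subsection{The rank of a family of functions}

It is convenient to define the rank without reference to a metric.

\begin{Def}
Let \(\delta\geq0\). Real functions \(h_1,\dots,h_N\) on a set \(X\) are \textit{\(\delta\)-independent} if there are \(x_1,\dots,x_N\in X\) and \(c_1,\dots,c_N\in\R\) such that
\begin{equation}\label{eq:independent}
h_i(x_i)+c_i>h_j(x_i)+c_j+\delta\qquad\text{whenever }i\neq j.
\end{equation}
For a family \(\mathcal A\) of functions, \(\rk_\delta\mathcal A\) is the supremum of all \(N\) such that \(\mathcal A\) contains \(N\) functions that are \(\delta\)-independent. For a kernel \(K\colon W\times X\to\R\) we put \(\rk_\delta K\coloneqq\rk_\delta\{K(w,\cdot):w\in W\}\).
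\end{Def}

Only the empty family has rank zero. Condition \eqref{eq:rank} says precisely that \(\rk_\delta d\leq r\).

\begin{Lem}\label{lem:calculus}
Let \(\mathcal A\) and \(\mathcal B\) be families of real functions on \(X\).
\begin{enumerate}
\item\label{it:closure} The pointwise closure of \(\{h+c:h\in\mathcal A,\,c\in\R\}\) has the same rank as \(\mathcal A\).
\item\label{it:sup} The real functions of the form \(\sup_\alpha(h_\alpha+c_\alpha)\), where \(h_\alpha\in\mathcal A\cup\mathcal B\) and \(c_\alpha\in\R\), form a family of rank at most \(\rk_\delta\mathcal A+\rk_\delta\mathcal B\).
\item\label{it:transpose} A kernel and its transpose have the same rank.
\end{enumerate}
\end{Lem}

\begin{proof}
The first claim holds because \eqref{eq:independent} consists of finitely many strict inequalities. If suprema as in \eqref{it:sup} satisfy \eqref{eq:independent}, we replace the \(i\)th one by a term that almost attains it at \(x_i\). This preserves \eqref{eq:independent} and yields independent members of \(\mathcal A\cup\mathcal B\). Finally, suppose that \eqref{eq:independent} holds for \(h_i=K(w_i,\cdot)\), and put \(c_i'\coloneqq-K(w_i,x_i)-c_i\). Then
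\[
K(w_i,x_j)+c_j'+\delta<-c_i=K(w_i,x_i)+c_i'
\]
for \(i\neq j\), so the functions \(K(\cdot,x_i)\) are \(\delta\)-independent.
\end{proof}

\subsection{Injective hulls}\label{sec:hulls}

We use the following facts about Isbell's injective hull \cite{Isb}, all of which can be found in \cite[Section 3]{Lan}. The hull \(E(X)\) is the set of functions \(p\colon X\to\R\) such that
\begin{equation}\label{eq:extremal}
p(x)=\sup_{y\in X}\bigl(d(x,y)-p(y)\bigr)\qquad\text{for all }x\in X,
\end{equation}
with the metric
\begin{equation}\label{eq:hullmetric}
d(p,q)=\sup_{x\in X}\abs{p(x)-q(x)}=\sup_{x\in X}\bigl(p(x)-q(x)\bigr).
\end{equation}
It is a complete injective space. The map \(x\mapsto d(x,\cdot)\) embeds \(X\) isometrically in \(E(X)\), and then \(d(p,x)=p(x)\). Isometric group actions on \(X\) extend to \(E(X)\).

The hull of a finite space is a polyhedral complex, and the combinatorial dimension of \(X\) is the supremum of \(\dim E(A)\) over all finite \(A\subset X\). To estimate it we use the following configurations. An \textit{\(N\)-frame} consists of points \(p_i\), \(q_i\in X\) and numbers \(\alpha_i\), \(\beta_i\), for \(1\leq i\leq N\), such that \(d(p_i,q_i)=\alpha_i+\beta_i\) and
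\begin{equation}\label{eq:frame}
d(p_i,p_j)<\alpha_i+\alpha_j,\qquad d(p_i,q_j)<\alpha_i+\beta_j,\qquad d(q_i,q_j)<\beta_i+\beta_j
\end{equation}
whenever \(i\neq j\). The next lemma is a form of Dress's criterion \cite{Dre}.

\begin{Lem}\label{lem:frames}
If \(X\) has no \(N\)-frame, then \(E(X)\) has combinatorial dimension less than \(N\).
\end{Lem}

\begin{proof}
Suppose that \(A\subset E(X)\) is finite and that \(u\) is an interior point of a cell of \(E(A)\) of dimension at least \(N\). Join \(p\), \(q\in A\) by an edge, possibly a loop, if \(u(p)+u(q)=d(p,q)\). The dimension of the cell is the number of bipartite components of this graph (see \cite[Section 4]{Lan}). Choosing an edge \(\{p_i,q_i\}\) in each of \(N\) components, we obtain an \(N\)-frame in \(E(X)\) with \(\alpha_i=u(p_i)\) and \(\beta_i=u(q_i)\).

By \eqref{eq:hullmetric} and \eqref{eq:extremal}, there are \(x_i\), \(y_i\in X\) for which
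\[
\varepsilon_i\coloneqq d(x_i,p_i)+d(p_i,q_i)+d(q_i,y_i)-d(x_i,y_i)\geq0
\]
is as small as we wish. If all \(\varepsilon_i\) are small enough, then these points and the numbers \(\alpha_i+d(x_i,p_i)-\varepsilon_i\) and \(\beta_i+d(q_i,y_i)\) form an \(N\)-frame in \(X\).
\end{proof}

The hull of a proper space need not be proper. The following criterion will be enough for us. We write \(\langle x,y\rangle\coloneqq d(x,o)+d(o,y)-d(x,y)\).

\begin{Lem}\label{lem:proper}
Suppose that for each integer \(R\geq1\) there is a finite partition of \(X\) such that \(\min\{R,\langle x,y\rangle\}\) depends only on the classes of \(x\) and \(y\). Then \(E(X)\) is proper.
\end{Lem}

\begin{proof}
Let \(p\in E(X)\) satisfy \(d(p,o)\leq R/3\), and put \(u\coloneqq p-d(o,\cdot)\). Then \(\abs u\leq R/3\), and \eqref{eq:extremal} reads
\[
u(x)=\sup_{y\in X}\bigl(-\langle x,y\rangle-u(y)\bigr).
\]
The supremum is unchanged if \(\langle x,y\rangle\) is replaced by \(\min\{R,\langle x,y\rangle\}\), as the affected terms are at most \(-2R/3\) before and after the replacement. Thus \(u\) is constant on each class. The closed ball of radius \(R/3\) about \(o\) is therefore isometric to a bounded subset of a finite-dimensional normed space. Being complete, it is compact.
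\end{proof}

\subsection{Spaces of finite coarse tropical rank}

We now verify the examples mentioned in the introduction. Let \(\mathbb K\) be a local field. Following Goldman and Iwahori \cite{GI}, we equip the set of norms on \(\mathbb K^m\) with the metric
\[
d(\nu,\nu')\coloneqq\sup_{v\neq0}\,\abs{\log\nu(v)-\log\nu'(v)}.
\]
For Garside groups we refer to \cite{Gar}. Such a group has a left-invariant lattice order \(\preceq\) with finite intervals. Right multiplication by the Garside element \(\Delta\) preserves this order, and \(y\Delta^{-1}\preceq x\) whenever \(y\) covers \(x\). We use the word metric of the finite generating set \(\{x:\Delta^{-1}\preceq x\preceq\Delta\}\). It equals \(\max\{D(x,y),D(y,x)\}\), where \(D(x,y)\coloneqq\min\{n\in\Z:y\preceq x\Delta^n\}\).

\begin{Prop}\label{prop:examples}
The coarse tropical rank satisfies the following bounds.
\begin{enumerate}
\item\label{it:hyp} It is at most \(2\) for a Gromov hyperbolic space. For a tree, \(\rk_0d\leq2\).
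\item\label{it:norms} It is at most \(2m\) for the space of norms on \(\mathbb K^m\).
\item\label{it:garside} It is at most \(2m\) for a Garside group in which every chain from \(1\) to \(\Delta\) has at most \(m\) steps.
\item\label{it:stable} It does not increase on passing to a subset or to the injective hull, and it is subadditive under \(\ell_\infty\)-products.
\end{enumerate}
\end{Prop}

\begin{proof}
For \eqref{it:hyp}, let \(h_i=d(z_i,\cdot)+c_i\), \(i=0,1,2\), and put \(e_{ij}\coloneqq d(z_i,z_j)+c_i+c_j\). We may assume that \(e_{12}\geq e_{01},e_{02}\). The four-point condition with additive constant \(\delta\) gives
\[
h_0+e_{12}\leq\max\{h_1+e_{02},\,h_2+e_{01}\}+\delta,
\]
and so \(h_0\leq\max\{h_1,h_2\}+\delta\).

For \eqref{it:norms}, take non-zero vectors \(v_0,\dots,v_m\), constants \(c_0,\dots,c_m\) and a non-trivial relation \(\sum t_jv_j=0\). If \(i\) maximizes \(\abs{t_i}e^{-c_i}\), then \(e^{c_i}\nu(v_i)\leq\sum_{j\neq i}e^{c_j}\nu(v_j)\) for every norm \(\nu\). Hence, with \(\delta=\log m\), the functions \(\nu\mapsto\log\nu(v)\) form a family of rank at most \(m\). By Lemma~\ref{lem:calculus}, the kernel \(\sup_v(\log\nu'(v)-\log\nu(v))\) and its transpose have rank at most \(m\), and their maximum has rank at most \(2m\).

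For \eqref{it:garside} it suffices, in the same way, to show that \(\rk_1D\leq m\). Suppose that the functions \(D(x_i,\cdot)\), \(1\leq i\leq N\), satisfy \eqref{eq:independent} with \(\delta=1\) at points \(y_i\), and that \(N\geq2\). We round the constants down to integers and multiply each \(x_i\) and \(y_i\) on the right by a suitable power of \(\Delta\). In this way we arrange that \(y_i\preceq x_j\) if and only if \(i\neq j\). Let \(y\) be the join of all \(y_j\). The join of the \(y_j\) with \(j\neq i\) lies below \(x_i\), so it differs from \(y\) and lies below some \(z_i\) that is covered by \(y\). Again \(y_j\preceq z_i\) if and only if \(j\neq i\). Consequently,
\[
y\succ z_1\succ z_1\wedge z_2\succ\dots\succ z_1\wedge\dots\wedge z_N\succeq y\Delta^{-1},
\]
and \(N\leq m\).

In \eqref{it:stable}, the claim on subsets is clear and the claim on products follows from Lemma~\ref{lem:calculus}\eqref{it:sup}. By \eqref{eq:extremal} and the same lemma, the kernel \(d\) has no larger rank on \(E(X)\times X\) than on \(X\times X\). Transposing, and then using \eqref{eq:hullmetric} in the same way, we obtain this bound on \(E(X)\times E(X)\).
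\end{proof}

\section{Constructing horofunctions without exponents}

In this section \(Y\) is the Cayley tree of \(F\), \(\rho\) is its metric, and \(\abs x\coloneqq\rho(e,x)\). We write \(x\wedge y\) for the longest common prefix of \(x\), \(y\in F\).

\subsection{The lamplighter group}

The elements of \((\Z/2\Z)\wr F\) are pairs \((\eta,x)\), where \(\eta\subset F\) is the finite set of lit lamps and \(x\in F\) is the position of the lamplighter. Four of the five standard generators move \(x\) to a neighbor, and the fifth switches the lamp at \(x\). A shortest walk from \(x\) to \(x'\) that visits a given finite set crosses the edges of \([x,x']\) once and the other edges of the spanned subtree twice. Therefore
\begin{equation}\label{eq:lampmetric}
d\bigl((\eta,x),(\eta',x')\bigr)=\#(\eta\triangle\eta')+2M-\rho(x,x'),
\end{equation}
where \(M\) is the number of edges of the subtree spanned by \((\eta\triangle\eta')\cup\{x,x'\}\).

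\begin{proof}[Proof of Theorem~\ref{thm:lamp}]
Put \(\varepsilon(0)\coloneqq1\), and \(\varepsilon(j)\coloneqq(-1)^i\) if \(i!\leq j<(i+1)!\). Let \(\zeta_m\) consist of all \(y\in F\) with \(\abs y=m\) and of those with \(\abs y<m\) and \(\varepsilon(\abs y)=-1\). If \((\eta,x)\) is fixed and \(m\) is large, then \(\eta\triangle\zeta_m\) spans the whole ball of radius \(m\). By \eqref{eq:lampmetric}, the points \((\zeta_m,e)\) converge to the horofunction
\[
h(\eta,x)=\sum_{y\in\eta}\varepsilon(\abs y)-\abs x .
\]

Write \(Z_n=(\eta_n,x_n)\). Then \((x_n)\) is a lazy simple random walk on \(F\). It satisfies \(\abs{x_n}/n\to2/5\) almost surely, and with some probability \(q>0\) we have \(x_n\neq e\) for all \(n\geq1\). By Kingman's theorem, \(\#\eta_n/n\) converges almost surely and in mean to a constant \(c\). Consider the event that the \(k\)th step is a switch and that \(x_j\neq x_k\) for all \(j\notin\{k-1,k\}\). By independence and symmetry of the steps, it has probability at least \(q^2/5\). Each \(k\leq n\) for which it occurs contributes a different element to \(\eta_n\). Hence \(c\geq q^2/5>0\).

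Now let \(n=(i+1)!-1\). Every \(y\in\eta_n\) satisfies \(\abs y<(i+1)!\). Since \((x_j)\) has positive speed, almost surely only \(O(i!)=o(n)\) of these lamps satisfy \(\abs y<i!\). It follows that
\[
\frac1n\,h(Z_n)=(-1)^ic-\frac25+o(1)\qquad(i\to\infty),
\]
and the theorem follows.
\end{proof}

\subsection{A metric built from the odometer}

We turn to Theorem~\ref{thm:injective}. The plan is to prescribe oscillating functions along certain rays in \(Y\), to add points whose distance functions they are, and to take the injective hull.

Let \(\Omega\) be the group of \(2\)-adic integers with its Haar measure and let \(T\omega\coloneqq\omega+1\). Put \(g(\omega)\coloneqq b\) if \(\omega\neq0\) has odd \(2\)-adic valuation, and \(g(\omega)\coloneqq a\) otherwise. This is the usual period-doubling coding of the odometer. Each \(Z_n(\omega)\) is a positive word of length \(n\), and a long word determines many digits of \(\omega\).

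\begin{Lem}\label{lem:recognize}
If \(g(\omega+t)=g(\omega'+t)\) for \(2^{j+1}\) consecutive integers \(t\), then \(\omega\equiv\omega'\pmod{2^j}\).
\end{Lem}

\begin{proof}
Otherwise \(\omega-\omega'\) has valuation \(i<j\). One of the given integers satisfies \(\omega+t\equiv2^{i+1}\pmod{2^{i+2}}\). Then \(\omega+t\) has valuation \(i+1\) and \(\omega'+t\) has valuation \(i\), so the two letters differ.
\end{proof}

For \(j\geq0\) let \(t_j(\omega)\) be the integer determined by
\begin{equation}\label{eq:kinks}
2\cdot2^j\leq t_j(\omega)<3\cdot2^j,\qquad\omega+t_j(\omega)\equiv0\pmod{2^j},
\end{equation}
and put \(t_{-1}(\omega)\coloneqq0\). Let \(\phi_\omega\colon[0,\infty)\to\R\) be the continuous function with \(\phi_\omega(0)=0\) whose slope on \([t_{j-1}(\omega),t_j(\omega)]\) is \(1/8\) if \(\lfloor\sqrt j\rfloor\) is even and \(1/16\) otherwise. Both slopes persist on intervals whose endpoints have arbitrarily large ratio. Thus
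\begin{equation}\label{eq:oscillation}
\liminf_{n\to\infty}\frac{\phi_\omega(n)}n=\frac1{16},\qquad\limsup_{n\to\infty}\frac{\phi_\omega(n)}n=\frac18 .
\end{equation}

The set \(L\coloneqq\{Z_n(\omega):n\geq0,\ \omega\in\Omega\}\) is the vertex set of a subtree of \(Y\) containing \(e\). By Lemma~\ref{lem:recognize}, the word \(Z_n(\omega)\) determines \(t_j(\omega)\) whenever \(2^{j+1}\leq n\), and all other \(t_j(\omega)\) exceed \(n\). Hence \(\phi(Z_n(\omega))\coloneqq\phi_\omega(n)\) is a well-defined function on \(L\). The function \(\psi(w)\coloneqq\abs w-\phi(w)\) increases by \(7/8\) or \(15/16\) when a letter is appended to \(w\).

We set \(X_0\coloneqq F\times L\). To \(z=(s,w)\in X_0\) we associate the segment \(I_z\coloneqq[s,sw]\subset Y\) and the function
\begin{equation}\label{eq:fz}
f_z(y)\coloneqq\rho(s,y)-\psi(w\wedge s^{-1}y)\qquad(y\in F),
\end{equation}
which we extend affinely over the edges of \(Y\). In other words, \(f_z\) follows \(\phi\) along \(I_z\) and grows with slope \(1\) as one moves away from \(I_z\). In particular, \(f_z\) is \(1\)-Lipschitz and \(f_z(y)\geq\rho(s,y)/16\). For \(z=(s,w)\) and \(z'=(s',w')\) we define \(d(z,z')\coloneqq\rho(w,w')\) if \(s=s'\), and
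\begin{equation}\label{eq:metric}
d(z,z')\coloneqq\max\bigl\{\rho(s,s'),\ \abs w+\abs{w'},\ \abs w+f_z(s'),\ \abs{w'}+f_{z'}(s)\bigr\}
\end{equation}
if \(s\neq s'\). The basepoint is \(o\coloneqq(e,e)\).

\begin{Lem}\label{lem:metric}
The function \(d\) is a metric on \(X_0\). Left multiplication on the first factor is an isometric action of \(F\), and \(d(o,so)=\abs s\) for all \(s\in F\).
\end{Lem}

\begin{proof}
Only the inequality \(d(z,z'')\leq d(z,z')+d(z',z'')\) needs an argument. Let \(s\), \(s'\), \(s''\) be the first coordinates. If they are distinct, then we check it for each term in \eqref{eq:metric}. It is clear for the first two. For the third we have
\[
\abs w+f_z(s'')\leq\bigl(\abs w+f_z(s')\bigr)+\rho(s',s''),
\]
and the fourth is symmetric. If \(s=s''\neq s'\), then we use \(\rho(w,w'')\leq\abs w+\abs{w''}\). Next, appending a letter to \(w\) raises \(\abs w\) by \(1\) and lowers \(f_z(y)\) by a number in \([0,1]\). So each term in \eqref{eq:metric} is \(1\)-Lipschitz in \(w\in L\). This settles the cases \(s=s'\neq s''\) and \(s\neq s'=s''\). The case \(s=s'=s''\) is trivial.
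\end{proof}

\subsection{Bounding the dimension}

The next proposition is the main step. The term \(\abs w+\abs{w'}\) in \eqref{eq:metric} will force a large frame to compare the functions \(f_z\) on a window that is short relative to its distance from the initial points of the segments \(I_z\). On such a window, Lemma~\ref{lem:recognize} leaves only boundedly many places where the slopes of \(\phi\) can change.

\begin{Prop}\label{prop:dimension}
There is an integer \(N\) such that \(X_0\) has no \(N\)-frame.
\end{Prop}

\begin{proof}
Suppose that there are \(N\)-frames \((p_i,q_i,\alpha_i,\beta_i)\) with \(N\) arbitrarily large. We shall discard indices several times. Each time the number of remaining indices still tends to infinity with \(N\), and we denote it again by \(N\). Twice we use that a finite directed graph with out-degrees at most \(2\) is \(5\)-colorable, and so has an independent set containing at least a fifth of its vertices.

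\smallskip
\textit{Step 1. Reduction to the functions \(f_z\).}
Consider two pseudometrics on \(X_0\). The first is \(\rho(s,s')\). The second is \(\rho(w,w')\) if \(s=s'\) and \(\abs w+\abs{w'}\) otherwise. Both are at most \(d\) and both are induced by maps to trees. If \(\tau\) is one of them and \(i\neq j\), then the four-point condition and \eqref{eq:frame} give
\[
\tau(p_i,q_i)+\tau(p_j,q_j)<\alpha_i+\beta_i+\alpha_j+\beta_j=d(p_i,q_i)+d(p_j,q_j).
\]
Hence \(\tau(p_i,q_i)=d(p_i,q_i)\) for at most one \(i\). We discard at most two indices and exchange \((p_i,\alpha_i)\) with \((q_i,\beta_i)\) where necessary. Then \(p_i=(s_i,w_i)\), the first coordinate \(y_i\) of \(q_i\) differs from \(s_i\), and \(d(p_i,q_i)=\abs{w_i}+f_{p_i}(y_i)\). Put
\[
u_i\coloneqq\abs{w_i}-\alpha_i,\qquad f_i\coloneqq f_{p_i}+u_i,\qquad I_i\coloneqq I_{p_i}.
\]
Then \(f_i(y_i)=\beta_i\), and for \(i\neq j\) the inequalities \eqref{eq:frame} imply
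\begin{alignat}{2}
\rho(y_i,y_j)&<f_i(y_i)+f_j(y_j),&&\label{eq:A}\\
f_j(y_i)&<f_i(y_i)&\qquad&\text{if }s_j\neq y_i,\label{eq:B}\\
u_i+u_j&<0&&\text{if }s_i\neq s_j.\label{eq:C}
\end{alignat}

We claim that no \(s\in F\) occurs three times among the \(s_i\). The formula \(\tau(w,v)\coloneqq\psi(w)+\psi(v)-2\psi(w\wedge v)\) defines a tree metric on \(L\). Let \(v(y)\) be the longest prefix of \(s^{-1}y\) that lies in \(L\). By \eqref{eq:fz}, \(f_{(s,w)}(y)\) is the sum of \(\frac12\tau(w,v(y))\), a function of \(w\) and a function of \(y\). So three indices with \(s_i=s\) would give \(\rk_0\tau\geq3\) by \eqref{eq:B}, contrary to Proposition~\ref{prop:examples}\eqref{it:hyp}.

We may thus assume that the \(s_i\) are distinct. By \eqref{eq:C}, after discarding one index we have \(u_i<0\) for all \(i\). For each \(i\) there is at most one \(j\) with \(s_j=y_i\). Passing to an independent set, we may assume that \eqref{eq:B} holds for all \(i\neq j\). In particular, the \(y_i\) are distinct. From now on we use only \eqref{eq:A}, \eqref{eq:B} and \(u_i<0\).

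\smallskip
\textit{Step 2. Reduction to a segment.}
There is a segment \(S\subset Y\) onto which the \(y_i\) have arbitrarily many distinct nearest-point projections. Indeed, start at \(y_1\) and always move on into a branch that contains the largest number of the \(y_i\), until none is left ahead. In one step the number of points ahead drops from \(n\) to no less than \((n-1)/4\), and each vertex at which it drops is the projection of some \(y_i\). So we may assume that the projections \(y_i'\in S\) are distinct.

Let \(U_i\) be the set of points of \(Y\setminus S\) that project to \(y_i'\). A segment meets at most two of these sets. Passing to an independent set, we may assume that \(I_j\cap U_i=\varnothing\) for \(i\neq j\). With \(e_i\coloneqq\rho(y_i,y_i')\) we then have
\[
f_j(y_i')=f_j(y_i)-e_i,\qquad f_i(y_i')\geq f_i(y_i)-e_i,\qquad\rho(y_i',y_j')=\rho(y_i,y_j)-e_i-e_j .
\]
Hence \eqref{eq:A} and \eqref{eq:B} remain true if each \(y_i\) is replaced by \(y_i'\). We make this replacement, identify \(S\) with a real interval whose vertices are integers, and order the indices so that \(y_1<\dots<y_N\).

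\smallskip
\textit{Step 3. The segments have a long overlap.}
Let \([l_i,r_i]\) be the projection of \(I_i\) to \(S\). It equals \(I_i\cap S\) unless it is a point. The slope of \(f_i\) on \(S\) is \(-1\) to the left of \(l_i\), is \(1\) to the right of \(r_i\), and has absolute value at most \(1/8\) in between. By \eqref{eq:B},
\begin{equation}\label{eq:increase}
\int_{y_j}^{y_i}(f_i'-f_j')\,dt>0\qquad\text{for }j<i.
\end{equation}
This forces \(r_j>y_j\) and \(l_i<y_i\). After discarding the first and the last index we therefore have \(l_i<y_i<r_i\) for all \(i\). For \(j<i\) it follows that
\begin{equation}\label{eq:slopes}
f_j'\geq-\tfrac18\quad\text{and}\quad f_i'\leq\tfrac18\qquad\text{on }[y_j,y_i],
\end{equation}
and \eqref{eq:increase} gives
\[
(l_i-y_j)_++(y_i-r_j)_+<\tfrac14(y_i-y_j).
\]
Put \(D\coloneqq y_N-y_1\). Taking \(j=1\) or \(i=N\), we find that \(l_i<y_1+D/4\) and \(r_i>y_N-D/4\) for all \(i\). Thus the segments \(I_i\) have more than \(D/2\) consecutive edges of \(S\) in common.

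The words \(w_i\) are positive, so all \(I_i\) traverse these edges in the same direction. After reflecting \(S\) and reversing the order of the indices if necessary, this is the increasing direction. Then there are integers \(m_i\) such that \(\rho(s_i,t)=t+m_i\) for \(t\in[l_i,r_i]\). Choose \(\omega_i\in\Omega\) with \(w_i=Z_{\abs{w_i}}(\omega_i)\). An edge \([t,t+1]\subset[l_i,r_i]\) has the label \(g(\omega_i+m_i+t)\), and \(f_i(t)=\phi_{\omega_i}(t+m_i)+u_i\) on \([l_i,r_i]\). Since \(D\geq N-1\) is large, there is \(k\geq0\) with \(2^{k+2}\leq D<2^{k+3}\). By Lemma~\ref{lem:recognize}, there is an integer \(\zeta\) such that
\begin{equation}\label{eq:phase}
\omega_i+m_i\equiv\zeta\pmod{2^k}\qquad\text{for all }i.
\end{equation}

\smallskip
\textit{Step 4. Counting.}
By \eqref{eq:B}, \eqref{eq:slopes} and \eqref{eq:A},
\[
2f_i(y_i)\geq f_1(y_i)+f_N(y_i)\geq f_1(y_1)+f_N(y_N)-\tfrac18D>\tfrac78D .
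\]
On the other hand, \(u_i<0\) implies that \(f_i(y_i)<(y_i+m_i)/8\). Hence \(y_i+m_i>7D/2\), and so \(t+m_i>2D\geq2^{k+3}\) for all \(t\in[y_1,y_N]\).

Suppose that \(f_i\) changes slope at some \(t\in[y_1,y_N]\cap(l_i,r_i)\). Then \(t+m_i=t_j(\omega_i)\) for some \(j\), and \(j\geq k\) by the estimate just obtained. By \eqref{eq:kinks} and \eqref{eq:phase}, we get \(\zeta+t\equiv0\pmod{2^k}\). The solutions of this congruence cut \([y_1,y_N]\) into at most nine intervals. On each of them every \(f_i\) is convex, with slopes in \(\{-1,\frac1{16},\frac18,1\}\).

Fix one such interval. For each \(y_i\) in it, choose an affine function \(A_i\) with one of these four slopes such that \(A_i\leq f_i\) on the interval and \(A_i(y_i)=f_i(y_i)\). If \(i\neq j\), then \eqref{eq:B} shows that \(A_i-A_j\) is positive at \(y_i\) and negative at \(y_j\). So the \(A_i\) have distinct slopes, and the interval contains at most four of the \(y_i\). We conclude that \(N\leq36\), a contradiction.
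\end{proof}

\subsection{Properness and proof of Theorem~\ref{thm:injective}}

It remains to check the hypothesis of Lemma~\ref{lem:proper}.

\begin{Lem}\label{lem:hullproper}
The space \(E(X_0)\) is proper.
\end{Lem}

\begin{proof}
For \(z=(s,w)\) we have \(d(z,o)=\max\{\abs s,\abs w+f_z(e)\}\). The numbers
\[
A(z)\coloneqq d(z,o)-\abs s,\qquad B(z)\coloneqq d(z,o)-\abs w,\qquad C(z)\coloneqq B(z)-f_z(e)
\]
are therefore non-negative multiples of \(1/16\). Put \(Q(z,y)\coloneqq f_z(e)+\abs y-f_z(y)\geq0\). If \(s\neq s'\), then by \eqref{eq:metric} the quantity \(\langle z,z'\rangle\) is the least of
\begin{equation}\label{eq:four}
\begin{aligned}
&A(z)+A(z')+2\abs{s\wedge s'},&\qquad&B(z)+B(z'),\\
&C(z)+A(z')+Q(z,s'),&&C(z')+A(z)+Q(z',s).
\end{aligned}
\end{equation}
If \(s=s'\), then it equals
\begin{equation}\label{eq:fifth}
B(z)+B(z')+2\abs{w\wedge w'}.
\end{equation}

Fix an integer \(R\geq1\) and put \(m\coloneqq16R\). We classify the points \(z\) by the following data: the numbers \(A(z)\), \(B(z)\), \(C(z)\) truncated at \(R\); the words \(s\) and \(w\) truncated after \(m\) letters; and the slopes of \(f_z\) on the edges of the ball of radius \(m\) about \(e\). There are finitely many classes.

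The number \(Q(z,y)\) is the sum, over the edges of \([e,y]\), of \(1\) minus the slope of \(f_z\). A summand vanishes if the edge leads away from \(I_z\), in which case all later summands vanish too. Otherwise it is at least \(7/8\). So \(\min\{R,Q(z,y)\}\) is determined by the first \(m\) edges. It follows that each expression in \eqref{eq:four} and \eqref{eq:fifth}, truncated at \(R\), depends only on the classes of \(z\) and \(z'\).

If \(\abs s<m\), then the classes also tell us whether \(s=s'\), and hence which formula applies. Suppose that \(\abs s\geq m\) and \(s=s'\). Then \(B(z)\geq f_z(e)\geq\abs s/16\geq R\), and \(\abs{s\wedge s'}\), \(Q(z,s')\), \(Q(z',s)\) are all at least \(\abs s\). So all five expressions are at least \(R\). Thus, for \(\abs s\geq m\), the truncated value of \(\langle z,z'\rangle\) can always be computed from \eqref{eq:four}. Now Lemma~\ref{lem:proper} applies.
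\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:injective}]
Let \(X\coloneqq E(X_0)\). This injective space is proper by Lemma~\ref{lem:hullproper}, and it has finite combinatorial dimension by Proposition~\ref{prop:dimension} and Lemma~\ref{lem:frames}. The action of \(F\) extends to \(X\), and it is proper since \(d(o,so)=\abs s\).

Fix \(\omega\in\Omega\) and put \(z_m\coloneqq(e,Z_m(\omega))\). Then \(z_0=o\) and \(d(z_m,z_{m'})=\abs{m-m'}\). Hence the functions \(d(z_m,\cdot)-m\) decrease to a horofunction \(h\) of \(X\). For \(1\leq n\leq m\), formula \eqref{eq:metric} gives
\[
d(z_m,Z_n(\omega)o)=\max\{n,\ m,\ m+\phi_\omega(n),\ n\}=m+\phi_\omega(n).
\]
So \(h(Z_n(\omega)o)=\phi_\omega(n)\), and \eqref{eq:oscillation} finishes the proof.
\end{proof}

\section{Lyapunov filtrations}

\subsection{Stationary families}

Let \(\N=\{0,1,\dots\}\), and let \(\Sigma\) be the space of sequences \(h\colon\N\to\R\) with \(h(0)=0\), with the product topology. The shift \(\theta\colon\Sigma\to\Sigma\) is given by \((\theta h)(n)\coloneqq h(n+1)-h(1)\).

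\begin{Def}
A \textit{stationary family} is a product-measurable set \(\cH\subset\Omega\times\Sigma\) whose fibers satisfy \(\theta\cH(\omega)\subset\cH(T\omega)\), and for which there is \(M\in L^1(\mu)\) such that \(h(1)\leq M(\omega)\) for all \(h\in\cH(\omega)\).
\end{Def}

Since \(\mu\) is complete and \(\Sigma\) is Polish, the projection to \(\Omega\) of a product-measurable set is measurable (see \cite[Theorem III.23]{CV}). Therefore
\[
a(n,\omega)\coloneqq\sup\{h(n):h\in\cH(\omega)\}
\]
is measurable in \(\omega\). The set where \(\cH(\omega)\neq\varnothing\) is mapped into itself by \(T\), so its measure is \(0\) or \(1\). In the latter case we call \(\cH\) \textit{non-trivial}. On this set \(a\) is real-valued, and \(h(n+m)=h(n)+(\theta^nh)(m)\) shows that
\[
a(n+m,\omega)\leq a(n,\omega)+a(m,T^n\omega).
\]
If \(\cH\) is non-trivial, then by Kingman's theorem \(a(n,\omega)/n\) converges almost surely to a constant \(\lambda(\cH)\in[-\infty,\infty)\). If this constant is finite, then \(a(1,\cdot)\) is integrable and the following result of Karlsson and Margulis applies; see also \cite[Lemma 5.1]{KL}.

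\begin{Prop}[Proposition 4.2 of \cite{KM}]\label{prop:KM}
Let \(a\) be a subadditive cocycle over \(T\) such that \(a(1,\cdot)\) is integrable and \(a(n,\omega)/n\to\lambda>-\infty\) almost surely. Then for almost every \(\omega\) and every \(\varepsilon>0\) there are \(K\) and infinitely many \(n\) such that
\[
a(n,\omega)-a(n-k,T^k\omega)\geq(\lambda-\varepsilon)k\qquad\text{for all }K\leq k\leq n.
\]
\end{Prop}

For a non-trivial stationary family \(\cH\) we put
\[
\cH'(\omega)\coloneqq\Bigl\{h\in\cH(\omega):\liminf_{n\to\infty}\frac{h(n)}n<\lambda(\cH)\Bigr\}.
\]
This is again a stationary family. Its members may be slow at quite different times. However, by Proposition~\ref{prop:KM}, any finite number of them fall far behind \(a\) at a common time. This is the reason for the next lemma.

\begin{Lem}\label{lem:drop}
Let \(\cH\) be a non-trivial stationary family such that \(\rk_\delta\cH(\omega)<\infty\) almost surely. Then \(\rk_\delta\cH'(\omega)<\rk_\delta\cH(\omega)\) almost surely.
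\end{Lem}

\begin{proof}
There is nothing to prove where \(\cH'(\omega)\) is empty. In particular, we may assume that \(\lambda\coloneqq\lambda(\cH)\) is finite. Fix \(\omega\) as in Proposition~\ref{prop:KM}, and suppose that \(h_1,\dots,h_N\in\cH'(\omega)\) satisfy \eqref{eq:independent} with times \(n_1,\dots,n_N\) and constants \(c_1,\dots,c_N\). It suffices to enlarge this system by a member of \(\cH(\omega)\).

Choose \(c_0\in\R\) such that
\begin{equation}\label{eq:c0}
a(n_i,\omega)+c_0+\delta<h_i(n_i)+c_i\qquad(1\leq i\leq N).
\end{equation}
Choose \(\varepsilon>0\) with \(\liminf h_i(n)/n<\lambda-2\varepsilon\) for all \(i\), and let \(K\) be given by Proposition~\ref{prop:KM}. For each \(i\) there is \(k_i\geq K\) such that
\[
h_i(k_i)\leq(\lambda-2\varepsilon)k_i\quad\text{and}\quad\varepsilon k_i\geq c_i-c_0+\delta+1 .
\]
Let \(n_0\geq\max_ik_i\) be one of the times provided by the proposition. Then
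\[
h_i(n_0)\leq h_i(k_i)+a(n_0-k_i,T^{k_i}\omega)\leq a(n_0,\omega)-\varepsilon k_i .
\]
Pick \(h_0\in\cH(\omega)\) with \(h_0(n_0)>a(n_0,\omega)-1\). For \(1\leq i\leq N\) we obtain
\[
h_0(n_0)+c_0>h_i(n_0)+\varepsilon k_i-1+c_0\geq h_i(n_0)+c_i+\delta .
\]
Moreover, \(h_i(n_i)+c_i>h_0(n_i)+c_0+\delta\) by \eqref{eq:c0}. Hence \(h_0,\dots,h_N\) are \(\delta\)-independent.
\end{proof}

Iterating the lemma, we obtain a multiplicative ergodic theorem in which neither a linear structure nor a metric appears.

\begin{Thm}\label{thm:abstract}
Let \(\cH\) be a non-trivial stationary family with \(\rk_\delta\cH(\omega)\leq r\) almost surely. Then there are \(k\leq r\) and non-trivial stationary families \(\cH=\cH_1\supset\dots\supset\cH_k\) such that the numbers \(\lambda_i\coloneqq\lambda(\cH_i)\) are strictly decreasing and the following holds almost surely, with \(\cH_{k+1}\coloneqq\varnothing\). For \(1\leq i\leq k\) the set \(\cH_i(\omega)\setminus\cH_{i+1}(\omega)\) is non-empty, and each of its members satisfies \(h(n)/n\to\lambda_i\).
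\end{Thm}

\begin{proof}
Put \(\cH_1\coloneqq\cH\), and \(\cH_{i+1}\coloneqq\cH_i'\) as long as this family is non-trivial. By Lemma~\ref{lem:drop}, the rank of almost every fiber drops at each step. So the inclusions are almost surely strict, and for some \(k\leq r\) almost all fibers of \(\cH_k'\) are empty. Clearly \(\lambda_{i+1}\leq\lambda_i\) for \(i<k\). Equality would give \(\cH_{i+1}'=\cH_{i+1}\), which Lemma~\ref{lem:drop} excludes. Finally, for almost every \(\omega\), all \(h\in\cH_i(\omega)\) satisfy \(\limsup h(n)/n\leq\lambda_i\), and those outside \(\cH_i'(\omega)\) satisfy \(\liminf h(n)/n\geq\lambda_i\).
\end{proof}

\begin{Rem}
Let \(A\colon\Omega\to\operatorname{GL}_m(\R)\) be measurable with \(\log^+\|A\|\) integrable. The sequences \(n\mapsto\log\|A(T^{n-1}\omega)\cdots A(\omega)v\|\), where \(\|v\|=1\), form a stationary family. Its rank is at most \(m\) by the proof of Proposition~\ref{prop:examples}\eqref{it:norms}. In this case Theorem~\ref{thm:abstract} gives the classical Oseledets filtration.
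\end{Rem}

\subsection{Proof of Theorem~\ref{thm:oseledets}}

We only have to restrict the metric functionals to the trajectory.

\begin{proof}[Proof of Theorem~\ref{thm:oseledets}]
Let \(\cH(\omega)\) be the set of all sequences \(n\mapsto h(Z_n(\omega)o)\) with \(h\in\overline X\). This set is compact. The sequences that come from a countable dense subset of \(X\) are dense in it and depend measurably on \(\omega\). Thus \(\cH\) is product-measurable. If \(h\in\overline X\), then \(h\circ g(\omega)-h(g(\omega)o)\in\overline X\) and \(h(g(\omega)o)\leq d(o,g(\omega)o)\). So \(\cH\) is a non-trivial stationary family. By Lemma~\ref{lem:calculus}\eqref{it:closure}, its fibers have rank at most \(r\), with \(\delta\) as in \eqref{eq:rank}.

We apply Theorem~\ref{thm:abstract} and let \(H_i(\omega)\) be the set of those \(h\in\overline X\) whose sequence lies in \(\cH_i(\omega)\). This gives the strict inclusions and both limit formulas. If \(h\) lies in the closure of \(H_i(\omega)\), then \(h(Z_no)\leq\sup_{h'\in H_i(\omega)}h'(Z_no)\) for all \(n\). Hence its exponent is at most \(\lambda_i\), and \(h\in H_i(\omega)\). So \(H_i(\omega)\) is closed. Finally, all exponents lie in \([-\ell,\ell]\), as \(\abs h\leq d(o,\cdot)\). The value \(\ell\) is attained by \(d(o,\cdot)\), and the value \(-\ell\) is attained by the theorem of Gou\"ezel and Karlsson \cite{GK} quoted in the introduction.
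\end{proof}

\subsection{Degrees of rational maps}

To prove Theorem~\ref{thm:rational} we need a substitute for the linear dependence of \(m+1\) vectors. It is provided by Siu's criterion \cite[Theorem 2.2.15]{Laz}: if \(B\) and \(B'\) are nef \(\mathbb Q\)-divisors on a projective variety of dimension \(m\) and \((B^m)>m\,(B^{m-1}\cdot B')\), then \(B-B'\) is big. This criterion has been used to estimate degrees of rational maps before, notably by Dang \cite{Dan}.

\begin{Lem}\label{lem:siu}
On the set of dominant rational self-maps of \(\PP^m\), consider the functions \(f\mapsto\log\deg(P\circ f)\), where \(P\in\C(\PP^m)\) is non-constant. For \(\delta=\log(2m^2)\), this family has rank at most \(m\).
\end{Lem}

\begin{proof}
Otherwise there are non-constant \(P_0,\dots,P_m\), dominant maps \(f_0,\dots,f_m\) and positive numbers \(a_0,\dots,a_m\) such that
\begin{equation}\label{eq:dominate}
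a_i\deg(P_i\circ f_i)>2m\sum_{j\neq i}a_j\deg(P_j\circ f_i)\qquad(0\leq i\leq m).
\end{equation}
We may assume that the \(a_i\) are rational. Choose a projective variety \(V\) and a birational morphism \(\pi\colon V\to\PP^m\) such that each \(P_j\circ\pi\) is a morphism to \(\PP^1\). The pullback \(D_j\) of a point under this morphism is a nef divisor on \(V\).

For each \(i\), choose a projective variety \(W\), a birational morphism \(p\colon W\to\PP^m\) and a morphism \(q\colon W\to V\) with \(\pi\circ q=f_i\circ p\). Let \(H\) be a hyperplane and put
\[
L_i(D)\coloneqq\bigl(q^*D\cdot(p^*H)^{m-1}\bigr)
\]
for \(\mathbb Q\)-Cartier divisors \(D\) on \(V\). Then \(L_i\) is linear and \(L_i(D_j)=\deg(P_j\circ f_i)\). As \(q\) is dominant, \(L_i\) is non-negative on effective divisors, and hence on big ones.

Let \(A\) be ample on \(V\), let \(\varepsilon>0\) be rational, and put \(B\coloneqq\sum_ja_jD_j+\varepsilon A\). This divisor is ample, and \(\sum_j(B^{m-1}\cdot a_jD_j)\leq(B^m)\). So for some \(i\) we have \((B^{m-1}\cdot a_iD_i)\leq(B^m)/(m+1)\). By Siu's criterion, \(B-(1+\frac1{2m})a_iD_i\) is big. Applying \(L_i\), we obtain
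\[
a_iL_i(D_i)\leq2m\sum_{j\neq i}a_jL_i(D_j)+2m\varepsilon L_i(A).
\]
For small \(\varepsilon\) this contradicts \eqref{eq:dominate}, whatever the index \(i\) is.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rational}]
Write \(F_n(\omega)\coloneqq f(\omega)\circ\dots\circ f(T^{n-1}\omega)\). Let \(\cH(\omega)\) be the closure in \(\Sigma\) of the set of sequences
\[
n\mapsto\log\deg(P\circ F_n(\omega))-\log\deg P,
\]
where \(P\) is non-constant. Membership in \(\cH(\omega)\) means that for each \(n\) the vector \((h(0),\dots,h(n))\) lies in a certain closed set, which depends only on \(f(\omega),\dots,f(T^{n-1}\omega)\). As \(f\) takes countably many values, \(\cH\) is product-measurable. The shift corresponds to replacing \(P\) by the non-constant function \(P\circ f(\omega)\), and \(\deg(P\circ f(\omega))\leq\deg P\cdot\deg f(\omega)\). Thus \(\cH\) is a non-trivial stationary family. By Lemmas~\ref{lem:siu} and \ref{lem:calculus}\eqref{it:closure}, its fibers have rank at most \(m\).

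Theorem~\ref{thm:abstract} shows that almost surely all the limits \(\lambda(\omega,P)\) exist and belong to \(\{\lambda_1,\dots,\lambda_k\}\), where \(k\leq m\). They are non-negative, so we may take \(\Lambda\coloneqq\{\lambda_1,\dots,\lambda_k\}\cap[0,\infty)\). The assertion on subfields holds because the degrees of \(P\pm Q\), \(PQ\) and \(P/Q\) are at most \(\deg P+\deg Q\).
\end{proof}

\end{document}
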